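\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Frob}{\operatorname{Frob}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Fam}{\mathfrak{F}}
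\newcommand{\Mean}{\mathbf{E}}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\title{Icosahedral Extensions Attached to Cusp Forms on \(\GL_2\) over Number Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let \(\pi\) be a cuspidal representation of \(\GL_2\) over an arbitrary number field, with central
character of finite order, whose Hecke eigenvalues are integers of a number field and whose Galois
conjugates are automorphic. We prove that \(\pi\) determines a projective Artin representation whose
Frobenius elements have the same orders as the Satake parameters of \(\pi\). In the icosahedral
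case this requires the construction of an \(A_5\)-extension, which we read off from a Fourier
coefficient of a residual Eisenstein series on \(E_8\). The same construction gives an existence
theorem for non-solvable quintic fields in terms of cusp forms on \(\GL_4\).
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let \(F\) be a number field with absolute Galois group \(\Gamma_F\), and let \(\pi\) be a cuspidal
automorphic representation of \(\GL_2(\A_F)\) with Satake parameters \(t_v(\pi)\). We call \(\pi\)
\textbf{integral} if its central character has finite order and the following conditions hold.
\begin{enumerate}
  \item[(I1)] For almost all \(v\), the trace of \(t_v(\pi)\) is an integer of a fixed number field.
  \item[(I2)] For every \(\gamma\in\Aut(\C)\) there is a cuspidal representation \(\pi^\gamma\) with
  \(t_v(\pi^\gamma)=\gamma(t_v(\pi))\) for almost all \(v\).
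\end{enumerate}
The strong Artin conjecture predicts that every irreducible \(\rho:\Gamma_F\to\GL_2(\C)\) gives rise
to an integral \(\pi\). In the other direction, Maass forms of Laplace eigenvalue \(1/4\) and their
analogues over \(F\) are expected to be integral and to come from Artin representations. For
holomorphic forms of weight one, Deligne and Serre \cite{DS} pass from integrality to a Galois
representation through congruences with forms of higher weight. No such congruences are known for
Maass forms, so one asks how much follows from integrality alone.

When \(F=\Q\), Sarnak \cite{Sarnak} showed that a Maass form with rational integer coefficients
comes from a solvable Artin representation. Brumley \cite{Brumley} extended this to conjugate pairs
of forms with coefficients in the integers of a real quadratic field other than \(\Q(\sqrt5)\). In
both works a symmetric power of degree at most four turns out not to be cuspidal, and the number
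field is then supplied by class field theory.

When the coefficients lie in \(\Q(\sqrt5)\), the expected Galois group is \(A_5\) and class field
theory supplies nothing. Ramakrishnan \cite{RamIco} introduced a class of \(s\)-icosahedral cusp
forms and proved that they are algebraic and tempered. Booker \cite{BookerIco} treated conjugate
pairs of Maass forms with coefficients in \(\Z[\frac{1+\sqrt5}{2}]\), and showed that the
coefficients are distributed as the Chebotarev density theorem would predict. Neither paper
produces an \(A_5\)-extension, and Booker explicitly leaves its existence open.

\subsection{Main result}

We construct this extension, with no restriction on the base field or on the field of coefficients.
We write \(\Pi\leftrightarrow\rho\) if \(t_v(\Pi)\) is conjugate to \(\rho(\Frob_v)\) for almost all
\(v\). Let \(\rho_4\) and \(\rho_5\) be the irreducible representations of \(A_5\) of dimensions 4
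and 5.

\begin{theorem}\label{main}
Let \(\pi\) be an integral cuspidal representation of \(\GL_2(\A_F)\) with central character
\(\omega\). Then there is an irreducible Artin representation \(\rho:\Gamma_F\to\GL_2(\C)\) such
that \(t_v(\pi)\) and \(\rho(\Frob_v)\) have the same order in \(\PGL_2(\C)\) for almost all \(v\).
It can be chosen so that one of the following holds.
\begin{enumerate}
  \item The image of \(\rho\) is solvable and \(\pi\leftrightarrow\rho\).
  \item The projective image of \(\rho\) is \(A_5\), and there is a twist \(\pi'\) of a conjugate
  of \(\pi\) such that
  \[
    \Sym^4\pi\otimes\omega^{-2}\leftrightarrow\rho_5,\qquad
    \pi\boxtimes\pi'^\vee\leftrightarrow\rho_4 .
  \]
\end{enumerate}
\end{theorem}

In case (2) the theorem falls short of \(\pi\leftrightarrow\rho\). It does not distinguish the two
classes of elements of order 5, and it does not see the scalar part of \(t_v(\pi)\). What remains,
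however, is a case of the strong Artin conjecture for the field just constructed.

\begin{corollary}\label{full}
In case (2) of Theorem \ref{main}, suppose that \(\rho\) is automorphic. Then \(\pi\) corresponds to
an Artin representation. When \(F=\Q\), it suffices that \(L(s,\rho)\) is entire.
\end{corollary}

Proofs of the holomorphy of all Artin \(L\)-functions have recently appeared in preprint form; see
\cite{Liu} and the references there. We do not use them.

Our second theorem is an analogue of the existence theorem of class field theory. It says that an
automorphic Euler product of degree five which is locally a Dedekind zeta function is globally one.

\begin{theorem}\label{quintic}
Let \(\tau\) be a cuspidal representation of \(\GL_4(\A_F)\) such that \(1\oplus t_v(\tau)\) is
conjugate to a permutation matrix for almost all \(v\). If its central character \(\omega_\tau\) is
nontrivial, assume that \(\tau\not\cong\tau\otimes\omega_\tau\). Then there is a quintic extension
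\(E/F\), whose Galois closure has group \(A_5\) or \(S_5\), such that
\[
  \zeta_E(s)=\zeta_F(s)L(s,\tau)
\]
up to finitely many Euler factors.
\end{theorem}

Section 2 collects the known results that we use. In section 3, we show with Siegel's theorem on
traces that an integral \(\pi\) is either solvable or gives cusp forms \(\sigma\) on \(\GL_5\) and
\(\tau\) on \(\GL_4\) which imitate \(\rho_5\) and \(\rho_4\). The function
\(L(s,\wedge^2\sigma\times\tau)\) then has a pole, and so does an Eisenstein series on \(E_8\). In
section 4, we study the local components of the residue. In section 5, we show that the residue has
a nonzero Fourier coefficient for the nilpotent orbit \(E_8(a_7)\). Such coefficients are indexed by
quintic algebras, and the local results determine how primes split in the algebra that occurs. The
last section deduces the statements above.

The Eisenstein series is the one used by Kim and Shahidi \cite{KS2} to study symmetric powers. The
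model for its residue is the work of Gan, Gurevich and Jiang \cite{GGJ}, who start from a cubic
field and construct automorphic forms on \(G_2\) whose Fourier coefficients single out that field.
We go from the automorphic form to the field.

\section{Preliminaries and notations}

\subsection{Functorial liftings and mean values}\label{mean}

Let \(\pi\) be a unitary cuspidal representation of \(\GL_2(\A_F)\) with central character
\(\omega\). The liftings \(\Ad\pi=\Sym^2\pi\otimes\omega^{-1}\), \(\Sym^3\pi\) and
\(A^4\pi=\Sym^4\pi\otimes\omega^{-2}\) are automorphic by \cite{GJ, KS1, Kim}. They are all cuspidal
unless \(\pi\) corresponds to a dihedral, tetrahedral or octahedral representation of the Weil group
\cite{KS1, KS2}, in which case we call \(\pi\) \textbf{solvable}. By \cite{Ram}, the product
\(\pi\boxtimes\pi'\) is automorphic, and it is cuspidal if \(\pi\) and \(\pi'\) are non-dihedral and
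not twists of each other. Moreover, \(\Ad\pi\cong\Ad\pi'\) implies that \(\pi'\) is a twist of
\(\pi\).

For a function \(f\) defined on almost all finite places, put
\[
  \Mean[f]=\lim_{s\to1^+}\Big(\log\frac1{s-1}\Big)^{-1}\sum_v f(v)q_v^{-s}
\]
when the limit exists. Density always means Dirichlet density. Suppose that each of \(\Pi,\Pi'\) is
unitary cuspidal, and is either tempered at almost all places or a twist of some \(\Sym^j\pi\) with
\(j\le4\). Then
\begin{equation}\label{orth}
  \Mean\big[\tr t_v(\Pi)\,\overline{\tr t_v(\Pi')}\big]=
  \begin{cases}1&\text{if }\Pi\cong\Pi',\\ 0&\text{otherwise.}\end{cases}
\end{equation}
This follows from the order of \(L(s,\Pi\times\Pi'^\vee)\) at \(s=1\) \cite{JS, Shahidi}, once the
higher prime powers are known to contribute a bounded amount to its logarithm. To check this, let
\(\alpha_v\ge1\) be the larger absolute value of an eigenvalue of \(t_v(\pi)\). We have
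\(\alpha_v\le q_v^{1/9}\) by \cite{KS2}, so
\[
  \sum_v\sum_{k\ge2}\alpha_v^{8k}q_v^{-k}\ll\sum_v\alpha_v^8q_v^{-10/9}
  \ll\sum_v\big(1+|\tr t_v(A^4\pi)|^2\big)q_v^{-10/9}<\infty .
\]

\subsection{The group \(E_8\) and quintic algebras}\label{e8}

Let \(G\) be the split group of type \(E_8\), with Lie algebra \(\fg\) and Weyl group \(W\). Its
dual group is \(G(\C)\). We identify weights with coweights through the invariant form for which
roots have squared length 2. Let \(P=LN\) be the standard maximal parabolic subgroup with \(L\) of
type \(A_4+A_3\), and let \(\lambda\) be the corresponding fundamental weight, so that
\((\lambda,\lambda)=20\). The derived group of \(L\) is \(\SL_5\times\SL_4\), and the quotient of
\(L\) by its centre \(\lambda(\mathbb{G}_m)\) is \(\PGL_5\times\PGL_4\). The grading
\(\fg=\bigoplus_{j=-5}^5\fg_j\) defined by \(\lambda\) is as follows, where we do not distinguish
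the standard representation of either factor from its dual.
\begin{equation}\label{grading}
\begin{array}{c|ccccc}
  j&1&2&3&4&5\\\hline
  \fg_j&\wedge^2 5\otimes4&5\otimes\wedge^2 4&5\otimes4&\wedge^2 5&4\\
  \dim\fg_j&40&30&20&10&4
\end{array}
\end{equation}

The group \(L\) has an open orbit on each of \(\fg_1\) and \(\fg_{-1}\), whose elements we call
\textbf{generic}. They lie in the distinguished nilpotent orbit \(\cO=E_8(a_7)\), which has
dimension 208 and neutral element \(2\lambda\). The stabilizer in \(L\) of a generic element is
\(S_5\); see \cite[\S13.1]{Carter}.

Let \(k\) be a field of characteristic zero, or a finite field of large characteristic, and let
\(x\in\fg_{-1}(k)\) be generic. The Galois action on the stabilizer of \(x\) defines a homomorphism
\[
  r_x:\Gamma_k\to\Aut(S_5)=S_5
\]
up to conjugacy, that is, a quintic \'etale algebra. The \(L(k)\)-orbits of generic elements inject
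into the first Galois cohomology of the stabilizer. As \(S_5\) equals its automorphism group, the
orbit of \(x\) is determined by \(r_x\). This is the parametrization of Wright and Yukie \cite{WY}.

On the dual side we fix a generic \(e\in\fg_1(\C)\) and regard its stabilizer \(S_5\) as a subgroup
of \(L(\C)\).

\begin{lemma}\label{embed}
The subgroup \(A_5\) lies in \(\SL_5(\C)\times\SL_4(\C)\), and its two projections are \(\rho_5\)
and \(\rho_4\).
\end{lemma}

\begin{proof}
The first claim holds because \(A_5\) is perfect. Let \(a\) and \(b\) be the characters of the two
projections, which are real. The map \(X\mapsto[X,e]\) is an \(A_5\)-isomorphism from \(\fg_0\) to
\(\fg_1\), so
\[
  a(g)^2+b(g)^2-1=\tfrac12\,b(g)\big(a(g)^2-a(g^2)\big).
\]
If \(g\) has order 2, then \(a(g)\) is 5 or 1 and \(b(g)\) is 4 or 0, according as the projection is
trivial or not. The identity excludes \((5,0)\) and \((1,4)\), so both projections are nontrivial.
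If \(g\) has order 3, it follows that \(b(g)=1\) and hence \(a(g)\in\{0,-1\}\). This forces the first
projection to be \(\rho_5\). If \(g\) has order 5, we then get \(b(g)^2=1\), which forces the second
to be \(\rho_4\).
\end{proof}

\subsection{Representations of the Weyl group}\label{weyl}

We normalize the Springer correspondence so that the trivial representation of \(W\) is attached to
the regular orbit. For a nilpotent element \(e'\), let \(\cB_{e'}\) be its Springer fibre and
\(A(e')\) the component group of its centralizer. For irreducible \(U\), let \(b(U)\) be the lowest
degree in which \(U\) occurs in the symmetric algebra of the reflection representation.

\begin{enumerate}
  \item[(W1)] The Springer representations attached to \(\cO\) are \(U_\eta\), where \(\eta\) is a
  partition of 5 other than \((1^5)\) and \((5)\) is the trivial local system. They satisfy
  \(U_\eta\cong U_\eta\otimes\sgn\). We have \(b(U_{(5)})=16\) and
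  \(b(U_{(4,1)})=b(U_{(3,2)})=18\). They lie in one family \(\Fam\), which is stable under tensoring
  by \(\sgn\) and whose members are all attached to orbits in \(\overline{\cO}\). See
  \cite[\S\S13.2--13.3]{Carter}.

  \item[(W2)] If \(e'\in\overline{\cO}\), then \(H^*(\cB_{e'})^{A(e')}\) contains \(U_{(5)}\). If
  \(e'\in\cO\), its other constituents are attached to orbits strictly larger than \(\cO\). See
  \cite{BorhoMac}.

  \item[(W3)] Let \(Q\) be a parabolic subgroup with Levi subgroup \(M\) and Richardson orbit
  \(\cO\). Then \(U_\eta\) occurs in \(\Ind_{W_M}^W\sgn\) only if \(\eta\) occurs in the permutation
  representation of \(S_5\) on the fibre of \(T^*(G/Q)\to\overline{\cO}\) over \(e\)
  \cite{BorhoMac}. This map has degree 1 for \(M\) of type \(A_4+A_3\), and degree 10 for \(M\) of
  type \(A_5+A_1\) \cite[Appendix]{Fu}. In the second case a point of the fibre has stabilizer
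  \(S_3\times S_2\), because \((1^5)\) cannot occur. Thus \(\eta=(5)\) in the first case, and
  \(\eta\in\{(5),(4,1),(3,2)\}\) in the second.

  \item[(W4)] Let \(M'\) be a root subsystem with \(n\) positive roots. Every constituent \(U\) of
  \(\Ind_{W_{M'}}^W\sgn\) has \(b(U)\ge n\), and exactly one has \(b(U)=n\) \cite[\S11.2]{Carter}.
  If \(M'\) comes from a subdiagram of the extended Dynkin diagram, this constituent is a Springer
  representation with trivial local system \cite{Lusztig09}.
\end{enumerate}

Now let \(\mathbb{F}_q\) have large characteristic. Write \(\chi_U\) for the constituent of
\(\Ind_{B(\mathbb{F}_q)}^{G(\mathbb{F}_q)}1\) labelled by \(U\), where \(B\) is a Borel subgroup. For
generic \(x\in\fg_{-1}(\mathbb{F}_q)\), let \(\Gamma_x\) be the generalized Gelfand--Graev character,
which is induced from the character of \(N(\mathbb{F}_q)\) defined by \(x\). The next fact is due to
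Kawanaka \cite{Kawanaka} and Lusztig \cite{Lusztig92}; see also \cite{DLM}.

\begin{enumerate}
  \item[(W5)] Suppose that \(\chi_U\) occurs in \(\Gamma_x\), and that its dimension is a polynomial
  in \(q\) of degree at most \(104=\frac12\dim\cO\). Then \(U\in\Fam\). Moreover, \(r_x\) is trivial
  if and only if \(U\) is one of the \(U_\eta\).
\end{enumerate}

The last assertion is part of Kawanaka's multiplicity formula. The unipotent characters in this
family are labelled by pairs \((a,\eta)\), with \(a\in S_5\) and \(\eta\) an irreducible
representation of the centralizer of \(a\). The Alvis--Curtis dual of the character \((a,\eta)\)
occurs in \(\Gamma_x\) exactly when \(a\) is conjugate to \(r_x(\Frob)\), and \(\chi_{U_\eta}\) has
the label \((1,\eta)\).

\section{Hecke eigenvalues of integral cusp forms}

In this section, we reduce Theorem \ref{main} to a statement about the following objects.

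\begin{definition}\label{pair}
Let \(\sigma\) and \(\tau\) be cuspidal representations of \(\GL_5(\A_F)\) and \(\GL_4(\A_F)\) with
trivial central characters. Let \(S\) be a finite set of places, containing the archimedean ones,
outside which they are unramified. We call \((\sigma,\tau)\) an \textbf{icosahedral pair} if every
\(v\notin S\) is of one of the types
\begin{enumerate}
  \item[(a)] \(t_v(\sigma)=\rho_5(g_v)\) and \(t_v(\tau)=\rho_4(g_v)\) for some \(g_v\in A_5\),
  \item[(b)] \(t_v(\sigma)=\diag(\alpha^4,\alpha^2,1,\alpha^{-2},\alpha^{-4})\) and
  \(t_v(\tau)=\diag(\alpha^2,1,1,\alpha^{-2})\) for some real \(\alpha>1\),
\end{enumerate}
and the places of type (a) where \(g_v\) has order \(1,2,3,5\) have densities
\(\frac1{60},\frac14,\frac13,\frac25\) respectively.
\end{definition}

Places of type (b) will be ruled out in section 5.

\begin{proposition}\label{dichotomy}
Let \(\pi\) be integral. Then either \(\pi\) corresponds to an Artin representation with solvable
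image, or there is a twist \(\pi'\) of a conjugate of \(\pi\), by a character of finite order, such
that \((A^4\pi,\pi\boxtimes\pi'^\vee)\) is an icosahedral pair. In the latter case, at each place of
type (a), the order of \(t_v(\pi)\) in \(\PGL_2(\C)\) is the order of \(g_v\).
\end{proposition}

\begin{remark}
For quadratic coefficient fields over \(\Q\), the distribution obtained below is in
\cite{Sarnak, Brumley, BookerIco}, and we follow their use of nonnegative polynomials. The first
step of the proof, which bounds the coefficient field, allows an arbitrary degree.
\end{remark}

\begin{proof}
Suppose first that \(\pi\) is solvable. If it is tetrahedral or octahedral, the representation of
the Weil group has finite projective image and determinant of finite order, so it has finite image.
If \(\pi\) is induced from a Hecke character \(\chi\) of a quadratic extension, then every
\(\pi^\gamma\) is dihedral and hence tempered. The values of \(\chi\) at almost all primes are then
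algebraic integers of bounded degree all of whose conjugates have absolute value 1. By Kronecker's
theorem \(\chi\) has finite order. Thus \(\pi\) corresponds to an Artin representation. The same
conclusion holds if some \(\pi^\gamma\) is solvable, so we assume from now on that none is.

We may twist \(\pi\) by a character of finite order, and so assume that the order of \(\omega\) is a
power of 2. There are finitely many \(\pi^\gamma\), and we choose \(S\) so that they are unramified
and (I1), (I2) hold outside \(S\). For \(v\notin S\) write
\[
  t_v(\pi)=z_vu_v,\qquad u_v\in\SL_2(\C),\qquad b_v=\tr u_v,\qquad y_v=b_v^2,
\]
where \(z_v\) is a root of unity of bounded 2-power order. We often drop the subscript \(v\). The
traces of \(\Ad\pi\) and \(A^4\pi\) are \(y-1\) and \(y^2-3y+1\). Since each \(\pi^\gamma\) is
unitary, \(\gamma(y)=|\tr t_v(\pi^\gamma)|^2\), so \(y\) is a totally nonnegative algebraic integer.
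By \eqref{orth}, for every \(\gamma\),
\begin{equation}\label{moments}
  \Mean[\gamma(y)^k]=1,\ 2,\ 5,\ 14\qquad\text{for }k=1,2,3,4 .
\end{equation}
Each \(\gamma\) acts on all the \(z_v\) as the \(m\)-th power for some odd \(m\). We put
\(\pi_\gamma=\pi^\gamma\otimes\omega^{(1-m)/2}\), which has Satake parameters \(z_v\gamma(u_v)\). We
call a set of places \textbf{negligible} if its indicator function \(\mathbf 1\) satisfies
\(\Mean[(1+y^4)\mathbf 1]=0\).

\smallskip
\textbf{The traces of \(A^4\pi\) are rational.}
Let \(X\) and \(Y\) be the averages of the conjugates of \(y-1\) and of \(y^2-3y+1\). Let \(D\) and
\(D'\) be the numbers of isomorphism classes among the \(\Ad\pi^\gamma\) and among the
\(A^4\pi^\gamma\), so that \(D'\le D\). By \eqref{orth},
\[
  \Mean[X]=\Mean[Y]=\Mean[XY]=0,\qquad \Mean[X^2]=1/D,\qquad \Mean[Y^2]=1/D'.
\]
Siegel \cite{Siegel} proved that the conjugates of a totally positive algebraic integer other than 1
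have average at least \(3/2\). Hence at each place \((X,Y)=(-1,1)\), or \((X,Y)=(0,-1)\), or
\(X\ge1/2\). In all three cases
\[
  \big(Y-\tfrac34X\big)^2+2X-1\ge0 .
\]
Taking mean values gives \(1/D'+9/(16D)\ge1\), so \(D'=1\). Therefore \(y^2-3y+1\in\Z\) for all
\(v\notin S\). If \(y\notin\Z\), its other conjugate is \(3-y\), and \(y(3-y)\) is an integer between
0 and \(9/4\). The values 0 and 2 make \(y\) rational. We conclude that
\[
  y\in\Z\qquad\text{or}\qquad y=\tfrac12(3\pm\sqrt5),
\]
and in particular \(D\le2\).

\smallskip
\textbf{The case \(D=1\) does not occur.}
Here \(y\in\Z\) for all \(v\notin S\). The function \(y(y-1)(y-2)(y-3)\) is nonnegative and has mean
value 0 by \eqref{moments}, so the places with \(y\ge4\) are negligible. By \eqref{moments} again,
the places with \(y=1,2,3\) have densities \(\frac12,0,\frac16\). Choose \(\gamma\) with
\(\gamma(\sqrt3)=-\sqrt3\). Then
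\[
  \Mean[(b^3-2b)\gamma(b)]=-\tfrac12-\tfrac36=-1 .
\]
This contradicts \eqref{orth} for \(\Sym^3\pi\otimes\omega^{-1}\) and \(\pi_\gamma\).

\smallskip
\textbf{The case \(D=2\).}
The function \(Y-X^2+X+1\) has mean value \(1/2\). It vanishes when \(y\in\Z\) and equals \(5/4\)
otherwise, so the places with \(y\notin\Z\) have density \(2/5\). The average of the conjugates of
\(y(y-1)(y-4)^2\) has mean value 1 by \eqref{moments}. It equals \(5/2\) when \(y\notin\Z\), which
accounts for the whole mean value, and it is nonnegative when \(y\in\Z\). Hence the places with
\(y\in\Z\setminus\{0,1,4\}\) are negligible. The first two moments now show that the places with
\(y=4,0,1\) have densities \(\frac1{60},\frac14,\frac13\).

Outside a negligible set, we therefore have \(b\in\{0,\pm1,\pm2,\frac12(\pm1\pm\sqrt5)\}\), and so
\(b\in\Q(\sqrt5)\) and \(b^3-2b\in\Z\). By \eqref{orth}, we get \(\pi_\gamma\cong\pi\) whenever
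\(\gamma\) fixes \(\sqrt5\), and \(\Sym^3\pi_\gamma\cong\Sym^3\pi\) for all \(\gamma\). Thus
\(b\in\Q(\sqrt5)\) and \(b^3-2b\in\Q\) at every \(v\notin S\). If \(y\in\Z\), these conditions force
\(b\in\Z\).

Put \(\pi'=\pi_\gamma\) for some \(\gamma\) with \(\gamma(\sqrt5)=-\sqrt5\). Since \(D=2\), it is not
a twist of \(\pi\), so \(\sigma=A^4\pi\) and \(\tau=\pi\boxtimes\pi'^\vee\) are cuspidal. Their
Satake parameters are \(\Sym^4u\) and \(u\otimes\gamma(u)\). If \(b\) is \(\pm2\), \(0\), \(\pm1\) or
irrational, a comparison of eigenvalues shows that \(v\) is of type (a) with \(g_v\) of order 1, 2, 3
or 5 respectively. For example, in the last case \(u=\pm\diag(\zeta,\zeta^{-1})\) and \(\gamma(u)\)
is conjugate to \(\pm\diag(\zeta^2,\zeta^{-2})\) with the same sign, where \(\zeta\) is a primitive
fifth root of unity. At the remaining places \(b\in\Z\) and \(|b|\ge3\), and these are of type (b).
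\end{proof}

\section{Spherical representations of \(p\)-adic \(E_8\)}

Let \(k\) be a \(p\)-adic field with residue field \(\mathbb{F}_q\). For semisimple \(t\in G(\C)\),
let \(J(t)\) be the irreducible spherical representation of \(G(k)\) with Satake parameter \(t\). If
\(V\) is a subquotient of an unramified principal series, the vectors fixed by the first congruence
subgroup form a representation of \(G(\mathbb{F}_q)\) with character \(\sum m_U\chi_U\). We write
\([V]=\bigoplus U^{m_U}\), a representation of \(W\). We use three facts about it.

\begin{enumerate}
  \item[(H1)] Let \(\mu\) be a real cocharacter. Let \(e'\) lie in the open orbit of the centralizer
  of \(\mu\) on the 1-eigenspace of \(\mu\) in \(\fg(\C)\). Then \([J(q^\mu)]\) is the space of
  invariants in \(H^*(\cB_{e'})\) of the common centralizer of \(\mu\) and \(e'\) \cite{KL, BM89}.

  \item[(H2)] Let \(s\) have finite order and commute with \(\mu\), and let \(Z\) be its centralizer.
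  Then \([J(sq^\mu)]\) is induced from the \(W_Z\)-module underlying the irreducible spherical
  module, with central character \(\mu\), of the graded Hecke algebra of \(Z\)
  \cite{Lusztig89, BM93}.

  \item[(H3)] If \(J(q^\mu)\) is unitary and \([J(q^\mu)]\) contains \(U_{(5)}\), then
  \((\mu,\mu)\le(\lambda,\lambda)\). This is the Dirac inequality \cite[Corollary 5.4]{BCT} for the
  distinguished orbit \(\cO\), combined with \cite{BM89, BM93}.
\end{enumerate}

The first proposition will exclude places of type (b).

\begin{proposition}\label{nonunitary}
Let \(\nu\) be the cocharacter \(\big((4,2,0,-2,-4),(2,0,0,-2)\big)\) of
\(\SL_5\times\SL_4\subset L\), and let \(0<c<1/8\). Then \(J(q^{\lambda+c\nu})\) is not unitary.
\end{proposition}

\begin{proof}
Put \(\mu=\lambda+c\nu\). By \eqref{grading}, the weights of \(\nu\) on \(\fg\) have absolute value
at most 8. Hence the 1-eigenspace of \(\mu\) lies in \(\fg_1\), and so in \(\overline{\cO}\). By (H1)
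and (W2), \([J(q^\mu)]\) contains \(U_{(5)}\). Since \(\nu\) is orthogonal to \(\lambda\), we have
\((\mu,\mu)>(\lambda,\lambda)\), and the claim follows from (H3).
\end{proof}

For places of type (a), we compare the copy of \(S_5\) in the dual group with the one that classifies
quintic algebras. Fix a nontrivial additive character \(\psi\) of \(k\). An element
\(x\in\fg_{-1}(k)\) defines a character \(\psi_x\) of \(N(k)\) through the Killing form. The choice
of \(\psi\) is immaterial, because \(\lambda(k^\times)\) acts on \(\fg_{-1}\) by all scalars.

\begin{proposition}\label{local}
There is an absolute constant \(p_0\) with the following property. Let \(k\) be unramified over
\(\Q_p\) with \(p>p_0\), let \(s\in A_5\subset L(\C)\), and put \(J=J(sq^\lambda)\).
\begin{enumerate}
  \item Every nilpotent orbit for which \(J\) has a nonzero generalized Whittaker functional lies in
  \(\overline{\cO}\).
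  \item Let \(x\in\fg_{-1}(k)\) be generic with \(r_x\) unramified, and suppose that
  \(\Hom_{N(k)}(J,\psi_x)\ne0\). Then \(r_x\) is trivial if and only if \(s=1\).
\end{enumerate}
\end{proposition}

\begin{proof}
Let \(Z\) be the centralizer of \(s\) in \(G(\C)\). We first find Levi subgroups \(M\) and \(M'\) of
\(Z\), of the types in the table, each having a base of roots on which \(\lambda\) takes the value 1.
The subgroup \(M\) is also a Levi subgroup of \(G(\C)\). The last column counts the positive roots of
\(M'\).
\[
\begin{array}{c|cccc}
  \text{order of }s&Z&M&M'&n\\\hline
  1&E_8&A_4+A_3&&\\
  2&D_8&A_4+A_3&D_4+A_3&18\\
  3&E_6+A_2&A_5+A_1&A_5+A_2&18\\
  5&A_4+A_4&A_4+A_3&A_4+A_4&20
\end{array}
\]
The centralizers of the elements of \(S_5\), and the orbit of \(e\) in each, are listed in
\cite{Sommers}. For order 5, the element \(e\) is regular in \(A_4+A_4\). This gives the last row,
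and also the first. An element of order 3 is the square of an element of order 6, and \(e\) is
regular in the centralizer \(A_5+A_2+A_1\) of the latter. This gives the third row, where the factor
\(A_1\) of \(M\) is taken inside \(A_2\). For order 2, the element \(e\) has partition \((7,5,3,1)\)
in \(D_8\). Up to the Weyl group of \(D_8\), we may then write \(\lambda\) in either of the forms
\[
  (3,2,1,0,-1\mid2,1,0),\qquad(2,1,0,-1\mid3,2,1,0),
\]
which give Levi subgroups of types \(A_4+D_3\) and \(A_3+D_4\).

It follows that \(sq^\lambda\) is the parameter of an unramified character of the Levi subgroup dual
to \(M\). So \(J\) is a subquotient of a representation induced from a character of a parabolic
subgroup \(Q\) with Richardson orbit \(\cO\). Part (1) now follows from \cite[II.1.3]{MW87} and the
exactness of twisted Jacquet functors. The same reasoning applies to \(M'\) in the graded Hecke
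algebra of \(Z\). Using (H2), we obtain
\begin{equation}\label{bounds}
  [J]\subset\Ind_{W_M}^W1,\qquad\text{and}\qquad [J]\subset\Ind_{W_{M'}}^W1\quad\text{if }s\ne1 .
\end{equation}

We turn to (2). By Lang's theorem, every conjugacy class of \(S_5\) is the Frobenius class of a
generic element of \(\fg_{-1}(\mathbb{F}_q)\). For large \(p\), any integral lift of that element has
\'etale stabilizer, and so has the same Frobenius class. Since \(r_x\) determines the orbit of \(x\),
we may assume that \(x\) is integral with generic reduction \(\bar x\). By (1), the orbit of \(x\) is
maximal among the orbits that carry a generalized Whittaker functional on \(J\). By the theorem of
M\oe glin and Waldspurger \cite{MW87}, it is maximal among the orbits in the local character expansion
of \(J\). By Barbasch and Moy \cite{BM97}, this implies for large \(p\) that some \(\chi_U\) with
\(U\subset[J]\) occurs in \(\Gamma_{\bar x}\). As \(\dim G/Q=104\), we may apply (W5). Thus
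\(U\in\Fam\), and we must show that \(U\) is one of the \(U_\eta\) exactly when \(s=1\).

If \(s=1\), then \([J]=H^*(\cB_e)^{A(e)}\) by (H1). By (W1) and (W2), its only constituent in
\(\Fam\) is \(U_{(5)}\).

Let \(s\ne1\), and suppose that \(U=U_\eta\). By \eqref{bounds} and (W1), it occurs in both
\(\Ind_{W_M}^W\sgn\) and \(\Ind_{W_{M'}}^W\sgn\). The second gives \(b(U_\eta)\ge n\ge18\) by (W4), so
\(\eta\ne(5)\). By (W3), the order of \(s\) is 3 and \(b(U_\eta)=18=n\). But \(A_5+A_2\) comes from a
subdiagram of the extended Dynkin diagram, so (W4) shows that \(\eta=(5)\). This is a contradiction.
\end{proof}

\section{Quintic fields from residual Eisenstein series}

In this section, we prove the following theorem.

\begin{theorem}\label{field}
Let \((\sigma,\tau)\) be an icosahedral pair. Then there are no places of type (b), and there is a
surjective homomorphism \(r:\Gamma_F\to A_5\) such that \(r(\Frob_v)\) and \(g_v\) have the same order
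for almost all \(v\).
\end{theorem}

Let \(\Pi\) be the cuspidal representation of \(L(\A_F)\) pulled back from the representation
\(\sigma\otimes\tau\) of \(\PGL_5\times\PGL_4\). Its Satake parameter \(t_v(\Pi)\) is
\((t_v(\sigma),t_v(\tau))\in\SL_5(\C)\times\SL_4(\C)\). At a place of type (a), this is the element
\(g_v\in A_5\subset L(\C)\) by Lemma \ref{embed}.

\begin{lemma}\label{residue}
There is an irreducible square-integrable automorphic representation \(\mathcal R\) of \(G(\A_F)\)
with the following properties.
\begin{enumerate}
  \item For \(v\notin S\), its local component is \(J(t_v(\Pi)q_v^\lambda)\).
  \item Its constant term along a proper parabolic subgroup vanishes unless that subgroup is
  conjugate to \(P\).
  \item Its constant term along \(P\) is nonzero and cuspidal on \(L\), and left translation by
  \(\lambda(a)\) multiplies it by \(|a|^{90}\) for \(a\in\A_F^\times\).
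\end{enumerate}
\end{lemma}

\begin{proof}
Consider the Eisenstein series obtained by normalized induction from \(\Pi\otimes|\lambda|^z\), for
sections that are spherical outside \(S\). By Langlands \cite{Langlands}, the intertwining operator
in its constant term is the product of the local operators at \(S\) and the scalar
\[
  \prod_{j=1}^5\frac{L^S(jz,\Pi,\fg_j)}{L^S(1+jz,\Pi,\fg_j)} .
\]
At a place of type (b), the eigenvalues of \(t_v(\Pi)\) on \(\fg_j\) are positive and at most
\(\alpha^8\), and \(\alpha^{8k}\le|\tr t_v(\sigma)^k|^2\). Comparing with
\(L^S(z,\sigma\times\sigma)\), we see that every \(L^S(z,\Pi,\fg_j)\) converges absolutely for
\(\operatorname{Re}z>1\). So all factors except \(L^S(z,\Pi,\fg_1)\) are finite and nonzero at \(z=1\).

Let \(\chi\) be the character of \(\wedge^2\rho_5\otimes\rho_4\). It has average 1 on \(A_5\), since
\(\wedge^2\rho_5\) is the sum of \(\rho_4\) and the two representations of dimension 3. The places of
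type (b) contribute positively, so as \(z\to1^+\),
\[
  \log L^S(z,\Pi,\fg_1)\ge\sum_{v\text{ of type (a)}}\chi(g_v)q_v^{-z}+O(1)
  =(1+o(1))\log\frac1{z-1}.
\]
A local intertwining operator does not vanish identically at any value of \(z\) (see \cite{Shahidi}).
Hence the Eisenstein series has a pole at \(z=1\) for a suitable section. The pole is simple and the
residue is square-integrable \cite[IV.3.11]{MW95}. We take for \(\mathcal R\) an irreducible summand
of the representation it generates.

Properties (1) and (2) are immediate. The constant term along \(P\) is nonzero because
\(\mathcal R\) is orthogonal to cusp forms, and it lies in the representation induced at \(z=-1\). By
\eqref{grading}, the modulus character of \(P\) takes the value \(|a|^{220}\) at \(\lambda(a)\). The
exponent is therefore \(110-(\lambda,\lambda)=90\).
\end{proof}

To find a nonzero Fourier coefficient of \(\mathcal R\), we use Whittaker pairs as in
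\cite{GGS, GGKPS}. These are pairs \((H,f)\) of elements of \(\fg(F)\), where \(H\) is semisimple
with rational eigenvalues and \([H,f]=-2f\). Write \(\fg^H_{>1}\) for the sum of the eigenspaces of
\(H\) with eigenvalue greater than 1, and similarly for other conditions. Write \(\fg^f\) for the
centralizer of \(f\). The coefficient \(\cF_{H,f}[\varphi]\) of an automorphic form \(\varphi\) is its
integral over the adelic quotient of the unipotent group with Lie algebra
\(\fg^H_{>1}\oplus(\fg^H_1\cap\fg^f)\), against the character defined by \(f\). The pair \((h,f)\) is
\textbf{neutral} if it is part of an \(\mathfrak{sl}_2\)-triple. We say that \(f\) \textbf{occurs} in
\(\mathcal R\) if its neutral coefficient is not identically zero on \(\mathcal R\).

Let \((H,f)\) and \((H',f)\) be Whittaker pairs with \([H,H']=0\) and \(\fg^H_{\ge1}\cap\fg^f=0\). The
last condition holds when \((H,f)\) is neutral. Let \(\varphi\in\mathcal R\).
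\begin{enumerate}
  \item[(F1)] If \(\cF_{H,f}[\varphi]=0\), then \(\cF_{H',f}[\varphi]=0\); see
  \cite[Theorem C]{GGS} and \cite[\S1.2]{GGKPS}.
  \item[(F2)] Suppose that no element with an orbit of larger dimension than that of \(f\) occurs in
  \(\mathcal R\). Then the converse of (F1) holds. If moreover 1 is an eigenvalue of neither \(H\)
  nor \(H'\), then
  \[
    \cF_{H,f}[\varphi](g)=\int_{V(\A_F)}\cF_{H',f}[\varphi](vg)\,dv,\qquad
    V=\exp\big(\fg^H_{>1}\cap\fg^{H'}_{<1}\big).
  \]
  This is \cite[Theorem B]{GGKPS}.
\end{enumerate}

\begin{proposition}\label{coefficient}
There is a generic \(x\in\fg_{-1}(F)\) such that the Fourier coefficient along \(N\) with respect to
\(\psi_x\) is not identically zero on \(\mathcal R\).
\end{proposition}

\begin{proof}
Let \(d\) be the largest dimension of the orbit of an element that occurs in \(\mathcal R\). A nonzero
global coefficient gives a nonzero local functional at each finite place. So by Proposition
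\ref{local}(1), applied at one place, every such element lies in \(\overline{\cO}\). It suffices to
prove that \(d=208\), because a neutral pair for an element of \(\cO(F)\) is conjugate under \(G(F)\)
to \((2\lambda,x)\) with \(x\in\fg_{-1}(F)\) generic.

Let \((h,f)\) be the standard neutral pair for a regular nilpotent element of \(\fg_0\). The orbit of
\(f\) is \(A_4+A_3\), of dimension 200. Put \(H_\pm=h\pm100\lambda\). Then \(\cF_{H_+,f}[\varphi]\) is
the Whittaker coefficient of the constant term of \(\varphi\) along \(P\). Cusp forms on
\(\PGL_5\times\PGL_4\) are generic, so we may fix \(\varphi\in\mathcal R\) for which it is nonzero. By
(F1), \(f\) occurs in \(\mathcal R\) and \(d\ge200\).

\smallskip
\textbf{The case \(d=200\).}
Put \(H=h-\lambda/100\). The eigenvalues of \(h\) on \(\fg^f\) are nonpositive, so
\(\fg^H_{\ge1}\cap\fg^f=0\). By (F1), \(\cF_{H,f}[\varphi]\ne0\). None of \(H,H_+,H_-\) has 1 as an
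eigenvalue, so (F2) gives two formulas
\[
  \cF_{H,f}[\varphi](g)=\int_{V_\pm(\A_F)}\cF_{H_\pm,f}[\varphi](vg)\,dv,
\]
where \(V_+\) and \(V_-\) have Lie algebras
\(\bigoplus_{j>0}\fg_{-j}\cap\fg^h_{\ge1}\) and \(\bigoplus_{j>0}\fg_j\cap\fg^h_{\ge2}\). The element
\(h\) has weights \(4,2,0,-2,-4\) and \(3,1,-1,-3\) on the two standard representations, so
\eqref{grading} gives
\[
\begin{array}{c|ccccc|c}
  j&1&2&3&4&5&\sum_j j\cdot\dim\\\hline
  \dim\fg_{-j}\cap\fg^h_{\ge1}&20&12&10&4&2&100\\
  \dim\fg_{j}\cap\fg^h_{\ge2}&13&12&6&4&1&76
\end{array}
\]
The longest element of \(W\) conjugates \(P\) to its opposite and \(\lambda\) to \(-\lambda\). Hence,
by Lemma \ref{residue}(3), left translation by \(\lambda(a)\) multiplies \(\cF_{H_\pm,f}[\varphi]\) by
\(|a|^{\pm90}\). Changing variables in the two integrals, we find that it multiplies
\(\cF_{H,f}[\varphi]\) both by \(|a|^{90-100}=|a|^{-10}\) and by \(|a|^{-90+76}=|a|^{-14}\). This is a
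contradiction.

\smallskip
\textbf{The case \(200<d<208\).}
Let \((h',f')\) be a neutral pair such that \(f'\) occurs and has an orbit of dimension \(d\). By
Lemma \ref{isotropic} below, there is a nontrivial cocharacter \(\mu\) defined over \(F\) which
centralizes \(h'\) and \(f'\). By (F2), the coefficient \(\cF_{h'+100\mu,f'}\) is not identically zero
on \(\mathcal R\). It factors through the constant term along the parabolic subgroup defined by
\(\mu\). By Lemma \ref{residue}(2), the centralizer of \(\mu\) is conjugate to \(L\). So \(f'\) is
conjugate to an element of \(\fg_0\), and \(d\le200\). This is again a contradiction.
\end{proof}

\begin{lemma}\label{isotropic}
Consider an \(\mathfrak{sl}_2\)-triple in \(\fg(F)\) whose orbit has dimension 202, 204 or 206. Then
the identity component \(C\) of its centralizer contains a nontrivial split torus.
\end{lemma}

\begin{proof}
By \cite[\S13.1]{Carter} there are five such orbits, and \(C\) is semisimple of the type shown below.
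Let \(T\subset\fg\) be the eigenspace of the neutral element with eigenvalue 9. We compute it by
restricting \(\fg\) to a subgroup of maximal rank containing the triple. The last column lists the
summands of \(\fg\) which contribute to \(T\).
\[
\begin{array}{c|c|c|l}
  \text{orbit}&C&\text{subgroup}&\text{summands}\\\hline
  E_7(a_5)&A_1&E_7+A_1&(56,2)\\
  E_6(a_3)+A_1&A_1&E_6+A_2&(27,3)\text{ and its dual}\\
  D_5(a_1)+A_2&A_1&D_5+A_3&(16,4)\text{ and its dual}\\
  D_6(a_2)&2A_1&D_6+2A_1&(32,2,1),\ (32',1,2)\\
  A_5+A_1&2A_1&A_5+A_2+A_1&(20,1,2),\ (15,3,1)\text{ and its dual}
\end{array}
\]
The largest weights of the neutral element on \(56,27,16,32,32',20,15\) are \(9,8,7,9,9,9,8\), and on
\(3,4\) they are \(1,2\). Each has multiplicity one. The neutral element acts trivially on the
representations denoted 2. In the first three rows, it follows that \(\dim T=2\) and that a maximal
torus of \(C\) acts on \(T\) nontrivially. In the last two rows, \(\dim T=4\), and a maximal torus
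acts with weights \(\pm\epsilon_1,\pm\epsilon_2\), where \(\epsilon_1\) and \(\epsilon_2\) are
independent. In each case \(T\) is geometrically the sum of the standard representations of the
simple factors of \(C\).

The space \(T\) is defined over \(F\). The commutant of \(C\) on \(T\) is therefore an \'etale
\(F\)-algebra \(F'\) of degree 1 or 2, over which \(T\) is free of rank 2. By comparing dimensions,
\(C\) is isogenous over \(F\) to \(\operatorname{Res}_{F'/F}\SL_2\), which is isotropic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{field}]
The local components of \(\mathcal R\) are unitary. At a place of type (b) we have
\(\alpha^4<q_v^{1/2}\) by \cite{JS}, so \(\alpha=q_v^c\) with \(0<c<1/8\). Proposition
\ref{nonunitary} shows that there is no such place.

Take \(x\) as in Proposition \ref{coefficient}, and put \(r=r_x:\Gamma_F\to S_5\). Let \(\Omega/F\) be
the Galois extension cut out by \(r\). Call a place \(v\notin S\) \textbf{good} if it is unramified in
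\(\Omega\) and \(F_v\) is unramified over \(\Q_p\) with \(p>p_0\). By Proposition \ref{local}(2),
\begin{equation}\label{split}
  r(\Frob_v)=1\iff g_v=1\qquad\text{for every good }v .
\end{equation}
By the Chebotarev density theorem, \([\Omega:F]=60\), so the image of \(r\) is \(A_5\).

It remains to treat a good place \(v\) where \(g_v\) has order \(\ell\in\{2,3,5\}\). Choose a cyclic
extension \(K/F\) of degree \(\ell\) in which \(v\) is inert, and let \(w\) be the place above \(v\).
Let \(\sigma_K\) and \(\tau_K\) be the base changes of \cite{AC}. If one of them were not cuspidal,
then \(\sigma\) or \(\tau\) would be isomorphic to its twist by a nontrivial character of
\(\Gal(K/F)\), and its trace would vanish on a set of density at least \(1/2\). But the traces of
\(\sigma\) and \(\tau\) vanish on sets of densities \(2/5\) and \(1/4\). So both are cuspidal.

All places of \(K\) not above \(S\) are of type (a). The four functions
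\(1,\tr\rho_4,\tr\rho_5,(\tr\rho_4)^2\) form a basis of the functions on \(A_5\) that depend only on
the order. Their mean values over \(K\) are given by \eqref{orth} and agree with their averages on
\(A_5\). Hence \((\sigma_K,\tau_K)\) is an icosahedral pair, and it gives a Galois extension
\(\Omega'/K\) satisfying \eqref{split}. Among the places of \(K\) of degree one over \(F\), with
finitely many exceptions, the same ones split completely in \(\Omega'\) and in \(\Omega K\).
Therefore \(\Omega'=\Omega K\).

In particular \(w\) is good for \(\Omega'\). Since \(g_w=g_v^\ell=1\), it splits completely in
\(\Omega K\), which means that \(r(\Frob_v)^\ell=1\). By \eqref{split}, \(r(\Frob_v)\ne1\). So
\(r(\Frob_v)\) has order \(\ell\).
\end{proof}

\section{Artin representations attached to cusp forms}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{dichotomy}, either (1) holds or \((A^4\pi,\pi\boxtimes\pi'^\vee)\) is an
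icosahedral pair. In the second case, let \(r:\Gamma_F\to A_5\) be given by Theorem \ref{field}. Embed
\(A_5\) in \(\PGL_2(\C)\), and lift \(r\) to an Artin representation \(\rho\) by Tate's theorem. Then
\(t_v(\pi)\), \(g_v\) and \(\rho(\Frob_v)\) have the same projective order for almost all \(v\). The
conjugacy classes of \(\rho_4(g)\) and \(\rho_5(g)\) depend only on the order of \(g\), so (2) holds.
\end{proof}

\begin{proof}[Proof of Corollary \ref{full}]
Let \(\pi_\rho\leftrightarrow\rho\), and let \(\rho_3=\Ad\rho\) and \(\rho_3'\) be the two irreducible
representations of \(A_5\) of dimension 3. By the construction of \(\pi'\), we have
\(\Ad\pi\boxplus\Ad\pi'\leftrightarrow\rho_3\oplus\rho_3'\). By the Chebotarev density theorem and
\eqref{orth}, \(\Ad\pi_\rho\) is isomorphic to \(\Ad\pi\) or to \(\Ad\pi'\). So \(\pi\) or \(\pi'\) is
a twist of \(\pi_\rho\), and the twisting character has finite order because the central characters
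do. Thus one of \(\pi,\pi'\) corresponds to an Artin representation. Each is a twist of a conjugate of
the other, so both do. The last statement follows from Booker's theorem \cite{BookerPoles} that an
irreducible two-dimensional Artin representation of \(\Gamma_\Q\) with entire \(L\)-function is
automorphic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{quintic}]
Extend \(\rho_4\) to the standard representation of \(S_5\), and write \(t_v(\tau)=\rho_4(g_v)\) with
\(g_v\in S_5\). Then \(\tau\) is self-dual and \(\omega_\tau\) takes the value \(\sgn(g_v)\) at \(v\).
It suffices to find \(r:\Gamma_F\to S_5\), with image containing \(A_5\), such that \(r(\Frob_v)\) is
conjugate to \(g_v\) in \(S_5\) for almost all \(v\).

Suppose first that \(\omega_\tau=1\), so that \(g_v\in A_5\). Exactly one of \(L^S(s,\tau,\Sym^2)\)
and \(L^S(s,\tau,\wedge^2)\) has a pole at \(s=1\), and the other is finite and nonzero there
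\cite{JS, Shahidi}. Accordingly \(\Mean[\tr\rho_4(g_v^2)]\) is 1 or \(-1\). The value \(-1\) would
force \(g_v\) to have order 5 on a set of density one, contradicting \(\Mean[\tr\rho_4(g_v)]=0\). So
\(\tau\) is orthogonal. The functions \(1\), \(\tr\rho_4(g)\), \((\tr\rho_4(g))^2\) and
\(\tr\rho_4(g^2)\) form a basis of the functions of the order of \(g\), and we now know their mean
values. It follows that the orders of the \(g_v\) have the densities in Definition \ref{pair}.

By descent to split \(\SO_4\) \cite{GRS}, we have \(\tau=\pi\boxtimes\pi'^\vee\) for unitary cuspidal
representations \(\pi,\pi'\) of \(\GL_2(\A_F)\) with the same central character. The eigenvalues of
\(t_v(\tau)\) form two inverse pairs, and the ratio of the eigenvalues of \(t_v(\pi)\) is the product
of one member of each pair. This ratio is a root of unity with the same order as \(g_v\). Hence
\(t_v(A^4\pi)=\rho_5(g_v)\). The representation \(\pi\) is not dihedral, because its trace vanishes on
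a set of density \(1/4\). It is not tetrahedral or octahedral, because the order 5 occurs. So
\((A^4\pi,\tau)\) is an icosahedral pair, and Theorem \ref{field} provides \(r\).

Now suppose that \(\omega_\tau\) cuts out a quadratic extension \(K/F\). By hypothesis the base change
\(\tau_K\) is cuspidal, so the previous case gives an \(A_5\)-extension \(\Omega/K\). Up to a finite
set, the places of \(K\) that split completely in \(\Omega\) are stable under \(\Gal(K/F)\). Hence
\(\Omega/F\) is Galois, with group \(S_5\) or \(A_5\times C_2\). For almost all \(v\) inert in \(K\),
the element \(\Frob_v^2\) has the same order as \(g_v^2\). This order is never 5, because \(g_v\) is
odd. By the Chebotarev density theorem, the group is therefore \(S_5\). The three odd classes of
\(S_5\) are distinguished by the orders of their squares, and the even classes by their orders. So
\(\Frob_v\) is conjugate to \(g_v\) for almost all \(v\).
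\end{proof}

\end{document}
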